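\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\dist}{\mathbf{dist}}
\newcommand{\adist}{\widetilde{\mathbf{dist}}}
\newcommand{\vol}{\mathbf{vol}}
\newcommand{\Core}{\textnormal{\textsc{Core}}}
\newcommand{\Cluster}{\textnormal{\textsc{Cluster}}}
\newcommand{\Oh}{\widehat{O}}

\title{Fully Dynamic Approximate Shortest Paths in Weighted Graphs:\\
As Fast as Reachability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the fully dynamic $(1+\epsilon)$-approximate shortest path problem, an
undirected $n$-vertex graph $G$ undergoes edge insertions and deletions, and
we must provide estimates with
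$\dist_G(u,v)\le\adist(u,v)\le(1+\epsilon)\dist_G(u,v)$. For \emph{unweighted}
graphs, van den Brand, Forster and Nazari [FOCS 2022] achieved update time
$O(n^{1.407})$ for a single pair and $O(n^{1.529})$ for a single source. For
\emph{weighted} graphs, the best bound we know of is $\tilde O(n^{1.816})$ for
both problems, and it uses randomization.

We close this gap. For weighted graphs, we give \emph{deterministic}
algorithms with \emph{worst-case} update time $n^{1.407+o(1)}$ for a single
pair, $n^{1.529+o(1)}$ for a single source, and $n^{2+o(1)}$ for all pairs.
The bounds follow from a black-box reduction to dynamic reachability in acyclic
graphs of depth $n^{o(1)}$. For $\epsilon=n^{-o(1)}$, there is also a reduction
in the opposite direction.

Our main tool is a fully dynamic emulator with $n^{o(1)}$ hops in which only
$n^{o(1)}$ arcs change per update. We build it from the density-sensitive
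clustering that Probst Gutenberg and Wulff-Nilsen [SODA 2020] used for
decremental graphs.

The same emulator gives a distance oracle with update time $n^{1.529+o(1)}$ and
query time $n^{0.529+o(1)}$, which can also report approximate shortest paths
within its update time.
\end{abstract}

\section{Introduction}

Maintaining distances in a changing graph is one of the oldest problems in
dynamic algorithms. In this article, the graph $G=(V,E,w)$ is undirected, has
$n$ vertices and weights in $[1,W]$, and is \emph{fully dynamic}: each update
inserts or deletes one edge. We want $(1+\epsilon)$-approximate distances for
one pair of vertices, from one source to all vertices (SSSP), or between all
pairs (APSP). On dense graphs, running Dijkstra's algorithm after each update
takes time $\Theta(n^2)$.

The known subquadratic algorithms are algebraic. They count walks using a
dynamic matrix inverse, and their cost grows with the number of edges, or
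\emph{hops}, on these walks. For few hops, the cost is that of dynamic
reachability. In unweighted graphs, a path with many hops is long, so a sparse
emulator with small additive error approximates it well. Van den Brand, Forster
and Nazari \cite{BFN22} used this to match the bounds for reachability. In
weighted graphs, the additive error of such emulators scales with the heaviest
edge of the path \cite{EGN22}. Thus neither tool handles a path on which a few
heavy edges alternate with long runs of light ones, and the following question
has remained open.

\begin{quote}
\emph{Can $(1+\epsilon)$-approximate distances in fully dynamic weighted
undirected graphs be maintained as fast as reachability?}
\end{quote}

We answer it affirmatively, up to subpolynomial factors.

To state the results, we let $\Oh(\cdot)$ hide factors $n^{o(1)}$, and we let
$\omega(a,b,c)$ be the exponent of multiplying an $n^a\times n^b$ matrix by an
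$n^b\times n^c$ matrix. For comparison with earlier work, our numerical
exponents use the bounds of \cite{LU18}. Better bounds on matrix multiplication
improve them automatically.

\subsection{Related work}

\paragraph{Dynamic reachability.}
Sankowski's dynamic matrix inverse \cite{San04} gives update time
$O(n^{1.529})$ and query time $O(n^{0.529})$. Van den Brand, Nanongkai and
Saranurak \cite{BNS19} obtained time $O(n^{1.407})$ for both operations. They
also derived matching lower bounds for a single pair and a single source from
their hinted matrix-vector conjectures. We do not rely on these conjectures.

\paragraph{Fully dynamic $(1+\epsilon)$-approximate distances.}
For weighted graphs, van den Brand and Nanongkai \cite{BN19} obtained
worst-case update time $\tilde O(n^{1.823})$ for SSSP and $\tilde O(n^{2.045})$
for APSP. They also gave an oracle with update time $\tilde O(n^{1.863})$ and
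query time $\tilde O(n^{0.666})$. With later bounds on matrix multiplication,
the first exponent becomes $1.816$, and Alokhina and van den Brand \cite{AB24}
support path queries within this update time. These algorithms are randomized
and also work for directed graphs. We know of no better update bounds for
weighted undirected graphs. For unweighted undirected graphs, algebraic data
structures were combined with near-additive spanners in \cite{BHP21}, and
\cite{BFN22} obtained deterministic update times $O(n^{1.407})$,
$O(n^{1.529})$ and $\Oh(n^2)$ for one pair, SSSP and APSP.

\paragraph{Other approximation ratios.}
Exact APSP can be maintained in amortized time $\tilde O(n^2)$ \cite{DI04}
and, with randomization, in worst-case time $\tilde O(n^{2.5})$ \cite{Mao24}.
Stretch $2+\epsilon$ is possible in amortized time $\Oh(m)$ on graphs with $m$
edges \cite{Ber09,BPS21}. Sublinear deterministic update times are known for
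large constant or subpolynomial stretch \cite{HLS24,KMP24}.

\paragraph{Hopsets and emulators.}
A hopset \cite{Coh00} adds edges to a graph so that all distances are nearly
realized by paths with few hops. Hopsets underlie the randomized almost-linear
algorithm for decremental SSSP \cite{HKN14}. Probst Gutenberg and Wulff-Nilsen
\cite{PW20} maintained a sparse low-hop emulator deterministically under
deletions. Their key idea is to replace random sampling by a
\emph{density-sensitive clustering}, in the tradition of \cite{Awe85,EP04}.
This approach led to the deterministic almost-linear algorithm of \cite{BPS21};
see \cite{CLMW26} for recent work on partially dynamic SSSP. The analyses of
these emulators use that distances only grow, and they bound only the total
number of changes.

\subsection{Our Contributions}

Throughout, we assume $0<\epsilon\le1$ and $\epsilon^{-1}\log(nW)=n^{o(1)}$.
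Our main result is the following.

\begin{theorem}\label{thm:main}
There are deterministic data structures with polynomial preprocessing time
that maintain $(1+\epsilon)$-approximate distances in a fully dynamic weighted
undirected graph within the following worst-case bounds.
\begin{enumerate}
\item Updates, and distance queries for arbitrary pairs, take time
$\Oh(n^{1.407})$.
\item For any $\mu\in[0,1]$, updates take time
$\Oh(n^{1+\mu}+n^{\omega(1,1,\mu)-\mu})$ and distance queries take time
$\Oh(n^\mu)$. A simple path of weight at most the estimate can be reported in
time $\Oh(n^{1+\mu})$. For $\mu=0.529$, the update time is $\Oh(n^{1.529})$.
\item For any fixed set $A\subseteq V$, the estimates for all pairs in
$A\times V$ are maintained explicitly with update time
$\Oh(n^{1.529}+|A|\,n)$.
\end{enumerate}
\end{theorem}

For $A=V$, the update time is $\Oh(n^2)$. This is optimal for explicit
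maintenance, since deleting one edge can disconnect $\Omega(n^2)$ pairs.

All three bounds come from one reduction. A \emph{DAG of depth $D$} is a
directed graph whose nodes have fixed ranks in $\{0,\dots,D\}$ and whose arcs
always go from a lower to a higher rank.

\begin{theorem}\label{thm:reduction}
Let $\Lambda=\epsilon^{-1}\log_2(2nW)$. There is a
$\gamma=\exp(O(\log^{3/4}n\cdot\log^{1/4}\Lambda))=n^{o(1)}$ with the following
property. Suppose that reachability in fully dynamic DAGs with at most
$\gamma n$ nodes and depth at most $\gamma$ can be maintained with worst-case
update time $U$ and query time $Q$. Then $(1+\epsilon)$-approximate distances
in fully dynamic weighted undirected graphs can be maintained with worst-case
update time $O(\gamma(U+Q+n))$ and query time $O(\gamma Q)$. The reduction is
deterministic.
\end{theorem}

The converse is easy. Given a DAG of depth $D$, make each arc an undirected
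edge whose weight is the rank difference of its ends. Let the rank of $v$
exceed that of $u$ by $a>0$. Then $\dist(u,v)=a$ if $u$ reaches $v$, and
$\dist(u,v)\ge a+2$ otherwise. An approximation with $\epsilon=1/D$ separates
the two cases. Hence approximate distances with $1/\epsilon=n^{o(1)}$ and
reachability at depth $n^{o(1)}$ have the same time per operation, up to a
factor $n^{o(1)}$ and an additive term $n^{1+o(1)}$. This equivalence is
unconditional.

\subsection{Overview and Techniques}

We maintain an \emph{emulator} $H$, which contains $G$ and in which every
distance of $G$ is nearly realized by a walk with $n^{o(1)}$ hops. After
rounding weights, finding such walks is a reachability problem of depth
$n^{o(1)}$. Each change to $H$ then costs an update of a matrix inverse. We can
therefore afford only $n^{o(1)}$ changes to $H$ per update, although we may
spend time $\Oh(n)$ on choosing them.

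\paragraph{Density-Sensitive Clusters.}
We start from the clustering of \cite{PW20}. Each center $c$ has a small ball,
its \emph{core}, and a ball of much larger radius, its \emph{cluster}. The radii
depend on the local density and are chosen so that the cluster has only
$n^{o(1)}$ times the volume of the core. Every vertex is close to some core.
From there it can jump far ahead through $c$, and the detour is negligible
compared to the jump. As in \cite{BPS21}, shrinking the clusters by a constant
factor ensures that \emph{every} vertex lies in only $n^{o(1)}$ of them.

\paragraph{Switching Clusters Off.}
All jumps through a center use one common arc, its \emph{switch}. When an
update touches a cluster, we delete the switch and abandon the cluster. This
takes $n^{o(1)}$ changes per update. A surviving cluster looks exactly as it
did when it was created, so we need no monotonicity of distances.

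\paragraph{Repairing only at Terminals.}
An abandoned cluster may contain $\Omega(n)$ vertices, and we cannot connect
them all to new centers. We do compute a fresh clustering, but we connect the
new centers only to the endpoints of recent updates, which we call
\emph{terminals}. Far from the terminals, the old emulator still works. Close
to a terminal, we walk to it in geometrically shrinking steps, each short enough
for the old emulator, and then jump through a new center. A repair multiplies
the number of hops by $n^{o(1)}$, so we arrange the repairs in a shallow
hierarchy. Hierarchies of recent endpoints are standard for dynamic vertex
sparsifiers \cite{CGH20,HLS24}. Steps that shrink near a damaged vertex are
familiar from fault-tolerant distance oracles \cite{ACGP16,CCFK17}.

\paragraph{Coarse Clusters and Accurate Weights.}
We have no time to run Dijkstra's algorithm on $G$. However, the shape of a
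cluster tolerates large errors, a fact also used in \cite{KMP24}, so we
cluster a sparse spanner. Only the weights of the new arcs must be accurate, and
we obtain them by querying $H$ itself. As in static hopset constructions
\cite{Coh00}, each weight relies only on arcs of smaller scales. Errors thus
accumulate over the $O(\log(nW))$ scales and not over time. Moreover, distances
near a surviving center do not change. We can therefore spread these queries
over many later updates, which gives worst-case bounds.

\section{Background}\label{sec:background}

We assume that the weights are integers in $[1,W]$. Real weights can be scaled
by $\lceil1/\epsilon\rceil$ and rounded up, which only changes $\epsilon$ by a
constant factor. Logarithms are binary unless stated otherwise, and $n$ is
sufficiently large.

\emph{Stage} $t$ processes the $t$-th update and results in the graph $G_t$.
We write $\dist_t$ for distances in $G_t$ and
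$B_t(v,r)=\{u:\dist_t(v,u)\le r\}$. For another graph $S$, we write $\dist_S$
and $B_S$. We fix the parameters
\begin{gather*}
L=\log(2nW),\qquad
k=\big\lceil(\log n/\log\Lambda)^{1/4}\big\rceil,\qquad
q=\lceil n^{1/k}\rceil,\qquad
\sigma=(2\lceil\log n\rceil)^k,\\
\delta=\frac{\epsilon}{54L},\qquad
b=\frac{12\sigma}{\delta},\qquad
h_j=(300\,L\,b^k)^{j+1}\quad(-1\le j\le k),\qquad h=h_k .
\end{gather*}
We call a quantity \emph{small} if it is at most $n^{O(1/k)}\Lambda^{O(k^3)}$.
By the choice of $k$, this is $\exp(O(\log^{3/4}n\cdot\log^{1/4}\Lambda))$. The
numbers $L,k,q,1/\delta$ and $h$ are small, and so is any product of a constant
number of small quantities.

\begin{definition}
For $t'\le t$, let $Z(t',t)$ be the set of endpoints of the edges updated at
stages $t'+1,\dots,t$. A vertex $x$ is \emph{$(t',r)$-clean} at stage $t$ if
$\dist_t(x,Z(t',t))>r$.
\end{definition}

\begin{claim}\label{clm:clean}
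The distance from $x$ to $Z(t',t)$ is the same in all of $G_{t'},\dots,G_t$.
If $x$ is $(t',r)$-clean at stage $t$, then these graphs have the same walks of
weight at most $r$ starting at $x$.
\end{claim}
\begin{proof}
Let $Z=Z(t',t)$. The graphs agree on all edges with an endpoint outside $Z$. In
any of them, a shortest path from $x$ to $Z$ meets $Z$ only in its last vertex,
so it exists in all of them. If the common distance exceeds $r$, then every walk
from $x$ of weight at most $r$ avoids $Z$, and so it also exists in all of them.
\end{proof}

We obtain a coarse spanner by the sparsification technique of \cite{EGIN97}.

\begin{lemma}\label{lma:spanner}
We can deterministically maintain a subgraph $S$ of $G_t$ with $O(n\log n)$
edges and $\dist_t\le\dist_S\le\sigma\cdot\dist_t$, in worst-case time
$O(kqn\log^2n)$ per update.
\end{lemma}
\begin{proof}
For any integer $\kappa\ge1$, a $(2\kappa-1)$-spanner with
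$O(\kappa n^{1+1/\kappa})$ edges of a weighted graph with $m$ edges can be
computed deterministically in time $O(\kappa(m+n))$ \cite{RTZ05}. We use
$\kappa=\lceil\log n\rceil$. Number the vertices, and take a rooted tree of
depth $k$ with $n$ leaves and at most $q$ children per node. Leaf $i$ holds the
edges whose smaller endpoint is $i$. Each inner node holds a spanner of the
union of the graphs at its children. Let $S$ be the graph at the root. Its
stretch is at most $(2\kappa-1)^k\le\sigma$. After an update, we recompute the
$k$ spanners above one leaf, each from $O(qn\log n)$ edges.
\end{proof}

The following known data structures are used only in Section~\ref{sec:together}.

\begin{theorem}[\cite{San04,BNS19}]\label{thm:inverse}
Let an $N\times N$ matrix over a field undergo changes of single entries while
staying invertible. There are deterministic data structures with polynomial
preprocessing that return any requested entry of the inverse, with the following
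worst-case numbers of field operations.
\begin{enumerate}
\item For any $0\le\mu\le1$: $\Oh(N^{1+\mu}+N^{\omega(1,1,\mu)-\mu})$ per
change and $\Oh(N^\mu)$ per query \cite{San04}. For $\mu=0.529$, the first
bound is $\Oh(N^{1.529})$.
\item For any $0\le\nu\le\mu\le1$:
$\Oh(N^{\mu+\nu}+N^{\omega(1,\nu,\mu)-\nu}+N^{\omega(1,1,\mu)-\mu})$ per change
or query \cite{BNS19}. For suitable $\mu$ and $\nu$, this is $\Oh(N^{1.407})$.
\end{enumerate}
\end{theorem}

\section{A graph cover with small overlap}\label{sec:cover}

We need a static version of the clustering of \cite{PW20}, with an overlap
bound at every vertex as in \cite{BPS21}. We include the short proof.

\begin{lemma}\label{lma:cover}
Let $S$ be a weighted graph on $V$, let $M=n+2|E(S)|$, let $\tau>0$ and put
$r_i=\tau b^i$. In time $O(kM^{1+1/k}\log M)$, we can compute a set of centers,
and for each center $c$ a level $i(c)\in\{0,\dots,k-1\}$ and the set
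$\Cluster(c)=B_S(c,r_{i(c)+1}/3)$, such that
\begin{enumerate}
\item every vertex $v$ has a center $c$ with $\dist_S(v,c)\le2r_{i(c)}$, and
\item every vertex lies in at most $kM^{1/k}$ clusters.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\vol(X)=\sum_{v\in X}(1+\deg_S(v))$, so that $\vol(V)=M$. While some
vertex $c$ violates the first property, we make it a center. Its level is the
least $i\ge0$ with
\[
\vol(B_S(c,r_{i+1}))\le M^{(i+1)/k}.
\]
This level is at most $k-1$. Put $\Core(c)=B_S(c,r_i)$. We have
$\vol(\Core(c))\ge M^{i/k}$, by minimality if $i>0$ and trivially if $i=0$. Two
centers of level $i$ are at distance more than $2r_i$, since otherwise the later
one would not have been chosen. Hence their cores are disjoint.

Suppose that a vertex lies in the clusters of centers $c_1,\dots,c_p$ of level
$i$. Since $b\ge3$, all their cores lie within distance
$2r_{i+1}/3+r_i\le r_{i+1}$ of $c_1$. Thus $pM^{i/k}\le M^{(i+1)/k}$. Summing
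over the levels gives the second property.

We find the level and the cluster of $c$ by running Dijkstra's algorithm from
$c$ and testing the inequality at radii $r_1,r_2,\dots$ in turn. This takes time
$O(\vol(B_S(c,r_{i+1}))\log M)=O(M^{1/k}\vol(\Core(c))\log M)$. The cores of
each level have total volume at most $M$, which gives the running time.
\end{proof}

A \emph{scale} is a power of two $\Delta\in[1,nW]$. There are at most $L$
scales. To compute \emph{the hubs of stage $t$}, we apply
Lemma~\ref{lma:cover} to the current spanner once for each scale $\Delta$, with
$\tau=\Delta/b^k$. Each center $c$ of level $i$ gives a \emph{hub} of scale
$\Delta$. It consists of $c$, the set $\Cluster(c)$, and the \emph{reach}
$R=r_i/\delta$. We denote a hub by its center, but hubs from different scales or
stages are different objects.

\begin{claim}\label{clm:hubs}
The hubs of stage $t$ can be computed in time $n$ times a small factor, and they
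have the following properties.
\begin{enumerate}
\item A hub $c$ of scale $\Delta$ and reach $R$ satisfies
$\Delta/b^k\le\delta R$ and $R\le\Delta/12$. Moreover,
\[
B_t(c,4R)\subseteq\Cluster(c)\subseteq B_t(c,\Delta/3).
\]
\item For every vertex $v$ and every scale, some hub $c$ of that scale has
$\dist_t(v,c)\le2\delta R$, where $R$ is its reach.
\item Every vertex lies in the clusters of at most $\Gamma$ hubs, where $\Gamma$
is small.
\end{enumerate}
\end{claim}
\begin{proof}
We have $\delta R=r_i\ge\Delta/b^k$. The radius of the cluster in $S$ is
$r_{i+1}/3=b\delta R/3=4\sigma R$, and this is at most $r_k/3=\Delta/3$. The
first two properties now follow from
$\dist_t\le\dist_S\le\sigma\cdot\dist_t$. As $M=O(n\log n)$, the running time
follows, and the third property holds with $\Gamma=LkM^{1/k}$.
\end{proof}

\section{The Fully Dynamic Emulator}\label{sec:emulator}

The emulator $H$ is a directed graph with nonnegative weights on $V$ and some
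auxiliary nodes. It contains both orientations of every edge of $G$. While we
maintain $H$, we query it through the following interface, which we implement in
Section~\ref{sec:estimator}.

\begin{definition}\label{def:estimator}
An \emph{estimator} follows the arc updates to $H$. Given $x,y\in V$, it returns
a value $e(x,y)\ge\dist_H(x,y)$. It guarantees that $e(x,x)=0$, and that
$e(x,y)\le(1+\delta)w(\pi)$ for every walk $\pi$ from $x$ to $y$ in $H$ that has
at most $h$ arcs and weight $w(\pi)\in[1,2nW]$.
\end{definition}

\subsection{Layers of Hubs}

For each \emph{tier} $j\in\{0,\dots,k\}$, let $p_j=q^{k-j}$. Then $p_0\ge n$,
$p_k=1$ and $p_j\le p_{j-1}/2$.

\begin{definition}
At each stage that is a multiple of $p_j$, we create a \emph{layer} $\lambda$ of
tier $j$, and we denote this stage by $t_\lambda$. The layer has its own copy of
the hubs of stage $t_\lambda$ and a set $T_\lambda$ of \emph{terminals}.
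\begin{itemize}
\item If $j=0$, then $T_\lambda=V$.
\item If $j>0$, the \emph{parent} of $\lambda$ is the layer $\lambda'$ of tier
$j-1$ with $t_\lambda-2p_{j-1}<t_{\lambda'}\le t_\lambda-p_{j-1}$, and
$T_\lambda=Z(t_{\lambda'},t_\lambda)$.
\end{itemize}
A \emph{port} of $\lambda$ is a pair $(c,v)$ of a hub $c$ of $\lambda$ and a
terminal $v\in T_\lambda\cap\Cluster(c)$. The hub $c$ is \emph{alive} at stage
$t$ if $\Cluster(c)\cap Z(t_\lambda,t)=\emptyset$. The layer is \emph{active}
from its creation until the end of stage $t_\lambda+4p_j-1$.
\end{definition}

During preprocessing, we run stages $0,\dots,4p_0$ on the initial graph without
updating any edge, and we skip every layer whose parent does not exist. Since
$2(p_0+\dots+p_{k-1})\le4p_0$, no layer is skipped from stage $4p_0$ on. The
actual updates are numbered from $4p_0+1$.

We use the following consequence of Claims~\ref{clm:clean} and \ref{clm:hubs}
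repeatedly.
\begin{equation}\label{eq:alive}
\text{If a hub $c$ of $\lambda$ with reach $R$ is alive, then $c$ is
$(t_\lambda,4R)$-clean.}
\end{equation}

Each hub $c$ owns two auxiliary nodes $c^{in}$ and $c^{out}$. To \emph{process}
a port $(c,v)$ of a hub with reach $R$, we do nothing if the hub is no longer
alive. Otherwise we query $e(c,v)$. If $e(c,v)\le2R$, we insert the \emph{port
arcs} $(v,c^{in})$ and $(c^{out},v)$, both with weight $e(c,v)$. Together with
the first port arcs of a hub, we insert its \emph{switch} $(c^{in},c^{out})$
with weight $0$.

A walk between vertices of $V$ can pass a hub only as
$v\to c^{in}\to c^{out}\to v'$. Since port arcs come in pairs, a walk that uses
only edges of $G$ and active layers can be reversed without changing its weight
or its number of arcs.

\subsection{Handling an Update}

At stage $t$, we perform the following steps in order. Here $j$ denotes the tier
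of the layer $\lambda$ in question.
\begin{enumerate}
\item Apply the edge update to $G$, to $H$ and to the spanner. In every stored
layer, find the hubs whose cluster contains an endpoint of the edge. Mark them
as no longer alive and delete their switches.
\item Create the layers of stage $t$. In each of them, store for every vertex
the list of hubs whose cluster contains it, and sort the ports by increasing
reach of their hubs.
\item For each layer $\lambda$ with $t_\lambda\le t<t_\lambda+p_j$, process the
next $1/p_j$ fraction of its ports (rounded up), in sorted order.
\item For each layer $\lambda$ with $t_\lambda+4p_j\le t<t_\lambda+5p_j$, delete
the next $1/p_j$ fraction of its arcs (rounded up). In the last of these stages,
discard the layer.
\end{enumerate}

\begin{claim}\label{clm:parent}
While a layer $\lambda$ of tier $j>0$ is active, its parent $\lambda'$ is active
and all ports of $\lambda'$ have been processed.
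\end{claim}
\begin{proof}
The ports of $\lambda'$ are processed by stage
$t_{\lambda'}+p_{j-1}-1<t_\lambda$. Further,
$t_\lambda+4p_j<(t_{\lambda'}+2p_{j-1})+2p_{j-1}=t_{\lambda'}+4p_{j-1}$.
\end{proof}

\begin{lemma}\label{lma:cost}
The emulator has $n$ times a small number of nodes. Each stage makes a small
number of arc changes and estimator queries. All its other work takes time $n$
times a small factor.
\end{lemma}
\begin{proof}
At most five layers per tier are stored at any time, and each has at most $nL$
hubs. A fixed pool of $10(k+1)nL$ auxiliary nodes therefore suffices, where we
reuse the nodes of discarded layers.

Step~1 deletes at most $2\Gamma$ switches per layer. A layer of tier $j>0$ has
at most $4p_{j-1}=4qp_j$ terminals, and a layer of tier $0$ has $n\le p_0$
terminals. So a layer of tier $j$ has at most $4q\Gamma p_j$ ports, and at most
three arcs per port. Hence Steps~3 and~4 make $O(q\Gamma)$ changes and queries
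per layer. In total, a stage makes $O(kq\Gamma)$ changes and queries. The
remaining work consists of updating the spanner and of creating and discarding
at most $k+1$ layers. Lemma~\ref{lma:spanner} and Claim~\ref{clm:hubs} bound its
cost.
\end{proof}

\section{Approximating Distances using the Emulator}\label{sec:stretch}

In this section, a \emph{moment} of stage $t$ is any point between two
operations after Step~1 has been completed. All estimator queries take place at
such moments. We first show that $H$ never underestimates a distance.

\begin{lemma}\label{lma:lower}
At every moment of stage $t$, we have $\dist_H(x,y)\ge\dist_t(x,y)$ for all
$x,y\in V$.
\end{lemma}
\begin{proof}
Only alive hubs have a switch. By the triangle inequality, it suffices to show
that the arcs of a port $(c,v)$ of an alive hub have weight at least
$\dist_t(c,v)$. We use induction on time. When these arcs were inserted, at a
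stage $t'\le t$, their weight $e(c,v)$ satisfied
$\dist_{t'}(c,v)\le e(c,v)\le2R$ by the induction hypothesis. By
\eqref{eq:alive} and Claim~\ref{clm:clean}, a shortest path from $c$ to $v$ in
$G_{t'}$ still exists in $G_t$.
\end{proof}

The next lemma is the heart of the analysis. For $s\ge-1$, let
$\alpha_s=(1+26\delta)^{s+1}$. Whenever $2^s\le nW$, we have $s+1\le L$ and thus
\begin{equation}\label{eq:alpha}
(1+\delta)\alpha_s\le\exp(27\delta L)=\exp(\epsilon/2)\le1+\epsilon\le2 .
\end{equation}

\begin{lemma}\label{lma:upper}
Consider a moment of stage $t$ at which a layer $\lambda$ of tier $j$ is active.
Let $x,y\in V$ have distance $d=\dist_t(x,y)\in[2^s,2^{s+1})$ for an integer
$s\ge0$. Suppose that
\begin{enumerate}
\item $x$ is $(t_\lambda,4d)$-clean, and
\item all ports of $\lambda$ whose hub has reach less than $d$ have been
processed.
\end{enumerate}
Then $H$ contains a walk from $x$ to $y$ with at most $h_j$ arcs and weight at
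most $\alpha_sd$, which uses only edges of $G$ and active layers.
\end{lemma}
\begin{proof}
We use induction on $s$, for all layers and moments simultaneously. Put
\[
\Delta=2^s,\qquad\tau=\Delta/b^k,\qquad\alpha=\alpha_{s-1}.
\]
We apply the induction hypothesis only to pairs at distance $d'<\Delta$, for
which it gives weight at most $\alpha d'$. If $d'=0$, we use the empty walk
instead. For $s=0$ no other case occurs, so the argument also covers the base
case. Distances and balls refer to $G_t$ unless indicated otherwise. Let $P$ be
a shortest path from $x$ to $y$. We first establish three ways to move in $H$.

\begin{claim}[Using a hub]\label{clm:port}
Let $c$ be an alive hub of $\lambda$ with scale $\Delta$ and reach $R$, and let
$v\in T_\lambda$ have $d'=\dist_t(c,v)\le R$. Then $H$ contains the switch of
$c$ and both arcs of the port $(c,v)$, and these two arcs have weight at most
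$(1+\delta)\alpha d'$.
\end{claim}
\begin{proof}
By \eqref{eq:alive} and Claim~\ref{clm:clean}, the distance from $c$ to $v$ has
been $d'$ since stage $t_\lambda$. So $v\in\Cluster(c)$, and $(c,v)$ is a port.
It has been processed, because $R\le\Delta/12<d$.

Consider the moment just before it was processed. The layer was active and the
hub was alive, so $c$ was $(t_\lambda,4d')$-clean. All ports of reach less than
$d'\le R$ had been processed, since they come earlier in the sorted order. If
$d'=0$, the estimator returned $0$. Otherwise, the induction hypothesis gives a
walk from $c$ to $v$ with at most $h_j\le h$ arcs and weight at most
$\alpha d'\le2nW$ at that moment. Its weight is at least $1$ by
Lemma~\ref{lma:lower}. In both cases, $e(c,v)\le(1+\delta)\alpha d'\le2R$ by
\eqref{eq:alpha}, so the port arcs were inserted. They and the switch are still
present, because the layer is active and the hub is alive.
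\end{proof}

\begin{claim}[Using the parent]\label{clm:old}
Let $d'=\dist_t(u,u')<\Delta$. Suppose that $B_t(u,4d')$ is contained in
$B_t(x,4d)$ and contains no terminal of $\lambda$. Then there is a walk from $u$
to $u'$ with at most $h_{j-1}$ arcs and weight at most $\alpha d'$.
\end{claim}
\begin{proof}
Since $u$ is not a terminal, we have $j>0$, and $\lambda$ has a parent
$\lambda'$. We have $Z(t_{\lambda'},t)=T_\lambda\cup Z(t_\lambda,t)$. The ball
$B_t(u,4d')$ avoids the first set by assumption, and the second because $x$ is
$(t_\lambda,4d)$-clean. Thus $u$ is $(t_{\lambda'},4d')$-clean. By
Claim~\ref{clm:parent}, the induction hypothesis applies to $\lambda'$.
\end{proof}

Call a vertex $u$ of $P$ \emph{near} if $\dist_t(u,T_\lambda)\le\tau$, and
\emph{far} otherwise. In both cases, $B_t(u,\tau)\subseteq B_t(x,4d)$.

\begin{claim}[Reaching a terminal]\label{clm:access}
Let $u$ be near and let $z$ be a terminal closest to $u$. Then there is a walk
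from $u$ to $z$ with at most $4L(h_{j-1}+1)$ arcs and weight at most
$\alpha\tau$.
\end{claim}
\begin{proof}
We follow a shortest path from $u$ to $z$ in rounds. Suppose that we are at a
vertex $a\ne z$ of this path, and let $\ell=\dist_t(a,z)$. The terminal $z$ is
also closest to $a$. Hence $B_t(a,4\ell/5)$ contains no terminal, and it is
contained in $B_t(u,\tau)$. Let $a'$ be the last vertex of the path within
distance $\ell/5$ of $a$. We go to $a'$ using Claim~\ref{clm:old}, and then take
the next edge of the path. The remaining distance is now less than $4\ell/5$.
Since distances are integers, we reach $z$ within $1+\log_{5/4}(nW)\le4L$
rounds. The weight used in each round is at most $\alpha$ times its progress.
\end{proof}

All walks in these claims use only edges of $G$ and active layers, so they can
be reversed.

\medskip\noindent\underline{Constructing the walk.}
We move along $P$ in steps, starting at $u=x$. Each step goes from $u$ to a
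vertex $u'$ of $P[u,y]$ as described below. If $u'\neq y$, the step then takes
the next edge of $P$. We stop on reaching $y$.

If $u$ is far, let $u'$ be the last vertex of $P[u,y]$ with
$\dist_t(u,u')\le\tau/4$. The ball $B_t(u,\tau)$ contains no terminal. So
Claim~\ref{clm:old} takes us to $u'$ with weight at most
$\alpha\cdot\dist_t(u,u')$.

If $u$ is near, Claim~\ref{clm:hubs} gives a hub $c$ of $\lambda$ with scale
$\Delta$ and reach $R$ such that $\dist_{t_\lambda}(u,c)\le2\delta R$. By
Claim~\ref{clm:clean}, the path $P$ exists in $G_{t_\lambda}$. So in
$G_{t_\lambda}$, all of $\Cluster(c)$ lies within distance
$d+2\delta R+\Delta/3\le2d$ of $x$. By the same claim, $Z(t_\lambda,t)$ has
distance more than $4d$ from $x$ in $G_{t_\lambda}$. Hence the hub is alive, and
\eqref{eq:alive} gives $\dist_t(u,c)\le2\delta R$.

Let $u'$ be the last \emph{near} vertex of $P[u,y]$ with $\dist_t(u,u')\le R/2$,
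possibly $u$ itself. Let $z$ and $z'$ be terminals closest to $u$ and $u'$.
Since $\tau\le\delta R$, we have
\[
\dist_t(c,z)\le3\delta R\le R
\qquad\text{and}\qquad
\dist_t(c,z')\le\dist_t(u,u')+3\delta R\le R .
\]
We go from $u$ to $z$ by Claim~\ref{clm:access}, then along
$z\to c^{in}\to c^{out}\to z'$ by Claim~\ref{clm:port}, and then from $z'$ to
$u'$ by reversing the walk of Claim~\ref{clm:access}. The weight is at most
\[
2\alpha\tau+(1+\delta)\alpha\big(\dist_t(u,u')+6\delta R\big)
\le(1+\delta)\alpha\big(\dist_t(u,u')+8\delta R\big).
\]

\noindent\underline{Bounding the weight.}
Let $u_1,\dots,u_g$ be the near vertices at which steps start, in order, and let
$R_1,\dots,R_g$ be the reaches of the hubs used. For $i<g$, the vertex $u_{i+1}$
is near and comes after the last near vertex within distance $R_i/2$ of $u_i$.
Thus $\dist_t(u_i,u_{i+1})>R_i/2$. Since also $R_g\le d$, we get
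$\sum_iR_i\le3d$. As $\delta\le1/24$, the whole walk has weight at most
\[
(1+\delta)\,\alpha\,(d+24\delta d)\le(1+26\delta)\,\alpha\,d=\alpha_sd .
\]

\noindent\underline{Bounding the number of arcs.}
Every reach $R_i$ is at least $\tau$, so $g\le3d/\tau$. Every step from a far
vertex, except possibly the last step, advances by more than $\tau/4$. As
$d/\tau<2b^k$, there are at most $7d/\tau+1\le15b^k$ steps. Each step uses at
most $8L(h_{j-1}+1)+4\le20Lh_{j-1}$ arcs. The total is at most
$300Lb^kh_{j-1}=h_j$.
\end{proof}

\begin{lemma}\label{lma:correct}
At the end of every stage $t\ge4p_0$, all $x,y\in V$ satisfy
\[
\dist_t(x,y)\le e(x,y)\le(1+\epsilon)\dist_t(x,y).
\]
\end{lemma}
\begin{proof}
The first inequality follows from Lemma~\ref{lma:lower}. For the second, we may
assume $0<\dist_t(x,y)<\infty$. Since $p_k=1$, a layer $\lambda$ of tier $k$ was
created at stage $t$, and all its ports were processed in this stage. The set
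$Z(t_\lambda,t)$ is empty, so Lemma~\ref{lma:upper} applies. The resulting walk
has at most $h$ arcs and weight in $[1,2nW]$. Definition~\ref{def:estimator} and
\eqref{eq:alpha} finish the proof.
\end{proof}

\section{Implementing the estimator efficiently}\label{sec:estimator}

We reduce the estimator to reachability by standard weight rounding \cite{KS97}.

\begin{lemma}\label{lma:estimator}
There is a DAG $\mathcal D$ of small depth, with $n$ times a small number of
nodes, such that the following holds. An arc change in $H$ causes a small number
of arc changes in $\mathcal D$, and an estimator query can be answered by a small
number of reachability queries in $\mathcal D$.
\end{lemma}
\begin{proof}
Let $D=\lceil2h/\delta\rceil+h$. For each power of two $\Delta\in[1,4nW]$, let
$\eta_\Delta=\delta\Delta/(2h)$. The DAG has a node $(\Delta,v,i)$ of rank $i$
for every such $\Delta$, every node $v$ of $H$, and every $i\in\{0,\dots,D\}$.
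An arc $(v,v')$ of weight $a$ in $H$ gives the arcs
\[
(\Delta,v,i)\to\big(\Delta,\,v',\,i+\lfloor a/\eta_\Delta\rfloor+1\big)
\]
for all $\Delta$ and $i$ for which both nodes exist. We define $e(x,y)$ as the
minimum of $i\eta_\Delta$ over all $\Delta$ and $i$ such that $(\Delta,x,0)$
reaches $(\Delta,y,i)$, and as $\infty$ if there are none. Each change or query
costs $O(DL)$ operations on $\mathcal D$.

Clearly $e(x,x)=0$. Weights are rounded up, so $e(x,y)\ge\dist_H(x,y)$. Now let
$\pi$ be a walk as in Definition~\ref{def:estimator}, and choose $\Delta$ with
$w(\pi)\le\Delta<2w(\pi)$. Following $\pi$ from $(\Delta,x,0)$ raises the rank by
at most $w(\pi)/\eta_\Delta+h\le D$. Hence
$e(x,y)\le w(\pi)+h\eta_\Delta\le(1+\delta)w(\pi)$.
\end{proof}

\section{Putting it all together}\label{sec:together}

We maintain $H$ as in Section~\ref{sec:emulator}, run the given reachability
data structure on $\mathcal D$, and answer a query with $\adist(x,y)=e(x,y)$.
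The answers are correct by Lemma~\ref{lma:correct}. The time bounds follow from
Lemmas~\ref{lma:cost} and \ref{lma:estimator}, where $\gamma$ is a small number
that bounds all the small factors involved. This proves
Theorem~\ref{thm:reduction}. It remains to derive Theorem~\ref{thm:main}.

\paragraph{Distance queries.}
Since $\mathcal D$ has small depth, we can decide reachability deterministically
by counting paths, as in \cite{KS02,BFN22}. Let $\mathcal D$ have $N=\Oh(n)$
nodes, depth $D$ and adjacency matrix $X$. If the nodes are ordered by rank,
then $I-X$ is triangular with unit diagonal, so it is invertible over every
field. Over the integers, the entry $Y_{uv}$ of $Y=(I-X)^{-1}=\sum_iX^i$ counts
the paths from $u$ to $v$. A path has at most one node of each rank, so
$Y_{uv}\le(N+1)^D$.

Take the $D+1$ smallest primes larger than $N$. They have $O(\log n)$ bits, and
their product exceeds $(N+1)^D$. Thus $u$ reaches $v$ if and only if $Y_{uv}$ is
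nonzero modulo one of them. We run a data structure from
Theorem~\ref{thm:inverse} modulo each prime, which costs a small factor. The
second data structure gives the first item of Theorem~\ref{thm:main}. The first
data structure gives the update and distance query times of the second item.

\paragraph{Reporting paths.}
With the arcs of each port $(c,v)$, we store a simple path from $c$ to $v$ in
$G$ whose weight is at most that of the arcs. This weight is at most $2R$. By
\eqref{eq:alive} and Claim~\ref{clm:clean}, the path stays in $G$ while the hub
is alive.

To find a path of weight at most $e(x,y)<\infty$, take the $\Delta$ and $i$ that
attain $e(x,y)$. With $N$ queries, mark all nodes that reach $(\Delta,y,i)$.
Then walk from $(\Delta,x,0)$ to $(\Delta,y,i)$ through marked nodes, in time
$O(DN)$. This gives a walk in $H$ with at most $D$ arcs and weight at most
$e(x,y)$, which passes only alive hubs. We replace each passage through a hub by
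the two stored paths and remove cycles, in time $O(Dn)$. The total time is
$\Oh(n^{1+\mu})$.

We use the same procedure to compute the stored path just before we insert the
arcs of a port. This happens a small number of times per stage, so the update
bound is unchanged. This completes the second item.

\paragraph{Explicit distances.}
We use the first data structure of Theorem~\ref{thm:inverse} with $\mu=0.529$.
In addition, we store modulo each prime the rows of $Y$ for all nodes
$(\Delta,x,0)$ with $x\in A$. Suppose that an arc $(u,v)$ of $\mathcal D$ is
inserted or deleted. A path uses this arc at most once, so each entry $Y_{aa'}$
changes by $\pm Y_{au}Y_{va'}$. We query column $u$ and row $v$ in time
$\Oh(n^{1.529})$ and update the stored rows in time $\Oh(|A|\,n)$. At the end of
the stage, we read off $e(x,y)$ for all $(x,y)\in A\times V$ in time
$\Oh(|A|\,n)$. This proves the third item and completes the proof of
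Theorem~\ref{thm:main}.

\section{Conclusion}

We have shown that $(1+\epsilon)$-approximate distances in fully dynamic
weighted undirected graphs reduce to reachability in shallow DAGs. The resulting
algorithms are deterministic and have worst-case bounds, and any faster
reachability data structure improves them, down to update time $n^{1+o(1)}$.

Several questions remain. Our clustering relies on the symmetry of distances, so
we obtain nothing for directed graphs. We also handle only edge updates, since
deleting a vertex of high degree creates too many terminals. Our bound for
reporting a path is $\Oh(n^{1.529})$, and we do not know whether it can be
lowered to the $\Oh(n^{1.407})$ needed for its length. Finally, it would be
interesting to make the overhead $\gamma$ polynomial in $1/\epsilon$ and
$\log(nW)$.

\end{document}
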